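\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\nc{\newcommand}
\nc\on{\operatorname}
\nc\mf{\mathfrak}\nc\mc{\mathcal}
\nc\Z{\mathbf Z}\nc\Q{\mathbf Q}\nc\R{\mathbf R}\nc\A{\mathbf A}\nc\T{\mathbf T}
\nc\mO{\mathcal O}\nc\HH{\mathrm H}
\nc\wt{\widetilde}\nc\wh{\widehat}\nc\ol{\overline}\nc\eps{\varepsilon}
\nc\GL{\on{GL}}\nc\Sp{\on{Sp}}\nc\Gal{\on{Gal}}\nc\Res{\on{Res}}
\nc\Frob{\on{Frob}}\nc\Sen{\on{Sen}}\nc\Cusp{\on{Cusp}}\nc\Tr{\on{Tr}}
\nc\la{\mathrm{la}}\nc\rig{\mathrm{rig}}\nc\cyc{\chi_{\mathrm{cyc}}}
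\nc\Ha{\mathrm{Ha}}\nc\pr{\mathrm{pr}}
\nc\tG{\wt G}\nc\tX{\wt X}\nc\Tcl{\wt\T_{\mathrm{cl}}}
\nc\cU{\mathcal U}\nc\cV{\mathcal V}\nc\cF{\mathcal F}\nc\cA{\mathcal A}
\nc\bH{\ol{\HH}}

\title{The infinitesimal character conjecture for $\GL_n$\\ over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a totally real or CM field and let $p$ be any prime. We prove that the center of the enveloping algebra acts on the locally analytic vectors of the entire $p$-adic completed cohomology of $\GL_n/F$ through the Sen polynomials of a Galois determinant valued in the big Hecke algebra. This holds in every degree, with or without compact supports, and proves the conjecture of Dospinescu--Pa\v{s}k\={u}nas--Schraen for these groups. Ivan\v{c}i\'c and McDonald had obtained it at non-Eisenstein decomposed generic maximal ideals, for CM fields containing an imaginary quadratic field and under a splitting condition on $p$.
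\end{abstract}

\tableofcontents

\section{Introduction}

Fix a prime $p$, a large enough finite extension $L/\Q_p$, a connected reductive group $G/\Q$ and a tame level $K^p$. Emerton's completed cohomology $\wt\HH^i=\wt\HH^i(K^p,L)$ carries commuting actions of $G(\Q_p)$ and of a big Hecke algebra $\T^S(K^p)$ \cite{Eme}. On its locally analytic vectors $\wt\HH^{i,\la}$ one also has the action of the center $Z(\mf g)$ of the enveloping algebra. Dospinescu--Pa\v{s}k\={u}nas--Schraen attach to a Galois representation $\rho$ a character $\zeta^C_\rho$ of $Z(\mf g)$ which records the Hodge--Tate--Sen weights of $\rho$. They predict that this construction links the two actions. We state their conjecture in the form used in \cite{IM}.

\begin{conjecture}[{\cite[Conjecture 9.34]{DPS}}]\label{conj}
If a continuous Hecke eigensystem $x:\T^S(K^p)[1/p]\to\ol\Q_p$ has kernel $\mf m_x$ and Galois representation $\rho_x$, then $(\wt\HH^i[\mf m_x])^{\la}\otimes_{\T^S(K^p),x}\ol\Q_p$ has infinitesimal character $\zeta^C_{\rho_x}$, for every $i$.
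\end{conjecture}

Pa\v{s}k\={u}nas--Quast \cite{PQ} extended the construction to a family of determinants $D$, and we write $\zeta_D^C$ for the resulting character. Our main theorem is the version in families of Conjecture \ref{conj} for $G=\Res_{F/\Q}\GL_n$. The notation is explained in Sections \ref{ss:notation} and \ref{ss:hecke}.

\begin{theorem}[Theorem \ref{thm:main2}]\label{thm:main}
Let $F$ be a totally real or CM field and $n\ge2$. Let $p$ be any prime and $K^p$ any tame level for $\GL_n/F$. The Hecke polynomials are the characteristic polynomials of Frobenius of a continuous determinant $D$ of $\Gal_{F,S}$ with values in $\T^S(K^p)$. For all $i\ge0$, the algebra $Z(\mf g)$ acts on $\wt\HH^{i,\la}$ and on $\wt\HH_c^{i,\la}$ through
\[
\zeta^C_D:Z(\mf g)\longrightarrow\T^S(K^p)^{\rig}.
\]
\end{theorem}

\begin{corollary}\label{cor:main}
Conjecture \ref{conj} holds for $\Res_{F/\Q}\GL_n$ whenever $F$ is totally real or CM.
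\end{corollary}

\begin{remark}
The theorem involves neither a localization nor a nilpotent ideal. The second point matters for the corollary, since an identity modulo a nilpotent ideal would only give a generalized infinitesimal character. The proof does not use the endoscopic classification for classical groups (see Theorem \ref{thm:classical}). We prove nothing for other number fields, where $\rho_x$ is not known to exist in general.
\end{remark}

The closest earlier result is due to Ivan\v{c}i\'c--McDonald \cite[Theorem 1.2]{IM}. They prove the assertion for $\wt\HH^{i,\la}_{\mf m}$ under four assumptions: $F$ is CM and contains an imaginary quadratic field, the $p$-adic places of $F^+$ split in $F$, $\mf m$ is non-Eisenstein, and $\mf m$ is decomposed generic. Theorem \ref{thm:main} removes all four. The cases in \cite{DPS,PQ} concern groups whose completed cohomology has dense locally algebraic vectors. For $n=2$, Ivan\v{c}i\'c \cite{Iva} studies a finer local--global compatibility, again at non-Eisenstein ideals. When $x$ comes from a regular algebraic cuspidal representation, A'Campo--Hevesi--Thorne--Whitmore \cite{AHTW} prove with no residual hypothesis that $\rho_x$ is de Rham with the expected weights. We do not use these last two works.

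\subsection{On the method of proof}

As in \cite{HLTT,Sch15,IM}, we regard $G$ as the Siegel Levi subgroup of a unitary or symplectic group $\tG$. The argument of \cite{IM} goes through the completed cohomology of $\tG$, where a vanishing theorem gives both a density statement and the injectivity of a boundary map. We replace that cohomology by a \v{C}ech complex $B^\bullet_\infty$ of perfectoid cusp forms on the anticanonical tower. It computes cohomology with supports in the preimage, under the Hodge--Tate period map, of one residue disc of the flag variety. We prove three things about it.
\begin{enumerate}[label=(\arabic*)]
\item The compactly supported cohomology of $G$ injects into the cohomology of $B_\infty^\bullet$, through the local cohomology at the zero-dimensional cusps (Proposition \ref{prop:inj}). The reason is that, on an affinoid perfectoid, every class at a cusp almost extends and can then be used as a test class.
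\item Normalized traces project $B^\bullet_\infty$ onto subcomplexes $B_r^\bullet$ of overconvergent cusp forms of finite level, and these projectors converge to the identity (Proposition \ref{prop:trace}).
\item On each $B^\bullet_r$ the Hecke action is analytic and classical cusp forms approximate everything. This determines the Sen polynomial there (Theorem \ref{thm:tG}).
\end{enumerate}
It follows that the expected identity holds on the cohomology of $G$ for the determinant attached to $\tG$. Twisting then isolates the factor $D$, as in \cite[Section 5]{IM}.

Several ideas come from earlier work. The anticanonical tower, the fake Hasse invariants and the normalized traces for Siegel varieties are from \cite{Sch15}. Combining a partial infinite level with the top cohomology of the unipotent radical to avoid nilpotent ideals is the idea of \cite{CGH}, where $p$ splits completely. Step (3) adapts an argument of Pan for modular curves \cite{Pan}. We describe overconvergent forms by an automorphy factor as in \cite{CHJ,BHW,DRW}. Our bound on traces follows Tate's method of estimating differents (see \cite{He} for another geometric instance), using the K\"ahler norm of \cite{Tem}.

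\subsection{Overview of sections}
Section \ref{s:setup} introduces the Hecke algebras, the group $\tG$ and the anticanonical tower. Section \ref{s:tG} proves (2) and (3). Section \ref{s:cusps} proves (1) and transfers the result to $G$. Section \ref{s:twist} constructs $D$ and completes the proof by twisting.

\subsection{Notations and conventions}\label{ss:notation}

From now on $F$ is totally real or CM, $c$ is its complex conjugation (possibly trivial), $F^+$ is the fixed field of $c$, and $G=\Res_{F/\Q}\GL_n$ with $n\ge 2$. The field $L$ contains the image of every embedding $\tau:F\to\ol\Q_p$ and has uniformizer $\varpi$. We let $C$ be the completion of $\ol\Q_p$ and fix an isomorphism $C\simeq\mathbf C$. ``Almost'' refers to the maximal ideal $\mf m_C\subset\mO_C$. The unit ball of a Banach space $W$ is $W^+$, and $L$-Banach spaces have norms in $|L|$. Frobenius elements and the Artin map are geometric, and $\cyc$ has Hodge--Tate--Sen weight $1$.

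We take $Z(\mf g)$ with coefficients in $L$, and write $z\mapsto z^\vee$ for the involution induced by $-1$ on $\mf g$. Let $V_\kappa$ be the algebraic representation of $G_L$ of highest weight $\kappa=(\kappa_{\tau,1}\ge\dots\ge\kappa_{\tau,n})_\tau$. Let $\Theta_\tau(X)\in Z(\mf g)[X]$ be the polynomial which acts on each $V_\kappa$ by $\prod_{i=1}^n(X-\kappa_{\tau,i}+i-1)$. The non-leading coefficients of the $\Theta_\tau$ freely generate $Z(\mf g)$, and
\begin{equation}\label{eq:thetadual}
\Theta^\vee_\tau(X)=(-1)^n\Theta_\tau(1-n-X).
\end{equation}
On $V_\kappa$ the roots of $\Theta_\tau^\vee$ are the integers $-(\kappa_{\tau,i}+n-i)$.

If $R=\prod R_{\mf m}$ is a product of complete Noetherian local $\mO_L$-algebras with finite residue fields, put $R^{\rig}=\prod\mO((\on{Spf}R_{\mf m})^{\rig})$. The image of $R[1/p]$ in it is dense. Determinants are those of \cite{Che}. A profinite $\mO_L$-algebra which is topologically generated by the coefficients of the characteristic polynomials of a continuous determinant of $\Gal_{F,S}$ is such a product, by \cite[Proposition 3.7]{Che}.

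By \cite[Theorem 1.1]{PQ}, a continuous determinant $D$ of $\Gal_F$ with values in $R$ has monic \emph{Sen polynomials} $\Sen_{D,\tau}\in R^{\rig}[X]$. They are functorial in $R$, and at each point their roots are the $\tau$-Hodge--Tate--Sen weights. The universal space of local determinants is reduced by \emph{loc.\,cit.}, so the following identities can be checked on points:
\begin{equation}\label{eq:sen}
\begin{gathered}
\Sen_{D_1D_2,\tau}=\Sen_{D_1,\tau}\Sen_{D_2,\tau},\qquad \Sen_{D^c,\tau}=\Sen_{D,\tau c},\\
\Sen_{D^\vee,\tau}(X)=(-1)^{\dim D}\Sen_{D,\tau}(-X),\qquad\Sen_{D\otimes\psi\cyc^k,\tau}(X)=\Sen_{D,\tau}(X-k).
\end{gathered}
\end{equation}
Here $\psi$ has finite order. When $\dim D=n$, the character of \cite{DPS,PQ}, normalized as in \cite[Section 4]{IM}, is the homomorphism given by
\[
\zeta^C_D(\Theta_\tau(X))=\Sen_{D,\tau}(X)\qquad\text{for all }\tau.
\]

\section{Setup}\label{s:setup}

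\subsection{Hecke algebras and cohomology for $\GL_n$}\label{ss:hecke}

Let $K=K_pK^p$ be a compact open subgroup of $G(\A^\infty)$. After conjugation we may assume $K\subset\GL_n(\wh\mO_F)$. Let $S$ be a finite set of rational primes which contains $p$ and the primes ramified in $F$, and away from which $K$ is maximal. For a finite place $v$ of $F$, ``$v\notin S$'' means that $v$ does not lie above $S$. Let $K_\infty\subset G(\R)$ be a maximal compact subgroup, and for neat $K$ put
\[
Y_K=G(\Q)\backslash G(\A)/K_\infty K,\qquad d=\dim Y_K.
\]
This is the product of $\R_{>0}$ with the space used in \cite{IM}. The extra factor only shifts compactly supported cohomology by one degree. The subscript $?$ will denote $\emptyset$ or $c$.

Let $\T^S$ be the spherical Hecke algebra over $\mO_L$ away from $S$. It contains the standard operators $T_{v,i}$, and we put
\[
P_v(X)=\sum_{i=0}^n(-1)^iq_v^{i(i-1)/2}T_{v,i}X^{n-i}.
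\]
We define $\T^S(K^p)$ as the closure, for pointwise convergence, of the image of $\T^S$ in the endomorphisms of $\wt\HH^*\oplus\wt\HH^*_c$. It is profinite, by admissibility. The Hecke algebra of \cite{IM} acts through it.

We call $K^p$ \emph{small} if it lies in a principal congruence subgroup whose level is at least $3$ and prime to $p$. \emph{We assume that $K^p$ is small until Theorem \ref{thm:main2}.} A \emph{discrete module} is an $\mO_L[K_p]$-module which is killed by a power of $p$ and on which an open subgroup acts trivially. It is the union of its finite submodules, and it defines a local system on $Y_K$. Let $\wh\T$ be the completion of $\T^S$ with respect to the annihilators of the groups $\HH^*(Y_K,M)\oplus\HH_c^*(Y_K,M)$, for $M$ finite. It does not depend on $K_p$, by Shapiro's lemma, and it surjects onto $\T^S(K^p)$.

\begin{definition}
Let $R$ be a profinite $\mO_L$-algebra and $I$ an open ideal. A Banach space on which $R$ acts by operators of norm at most $1$, with continuous orbit maps, is \emph{$I$-analytic} if $I$ acts by operators of norm at most $|p|^{1/2}$. It is \emph{analytic} if this holds for some $I$.
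\end{definition}

\begin{lemma}\label{lem:rig}
Suppose that the local factors of $R$ are Noetherian. The action on an $I$-analytic module extends to $R^{\rig}$, and the operator norm is bounded by a continuous seminorm on $R^{\rig}$ which depends only on $I$. A continuous map of analytic modules which commutes with a dense subalgebra of $R$ commutes with $R^{\rig}$.
\end{lemma}
\begin{proof}
Idempotents in $I$ act by zero, so we may assume that $R$ is semilocal, with radical $\mf r$. If $\mf r^k\subset I^2$, then $R[\mf r^k/p]$ acts by operators of norm at most $1$. The generic fiber of its $p$-adic completion is an affinoid open of $(\on{Spf}R)^{\rig}$. This proves the first assertion, and the second follows by density.
\end{proof}

\begin{definition}
An \emph{analytic representation} of $K_p$ is an $L$-Banach space $W$ with an isometric action such that $K_p\to\on{End}(W)$ is locally analytic for the operator norm.
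\end{definition}

This class is stable under duals and under twists by continuous characters, and $Z(\mf g)$ acts on its members by bounded equivariant operators. Let $K(p^s)\subset G(\Q_p)$ be the principal congruence subgroup, and let $\mathbb K_s$ be the affinoid group $1+p^s\on{M}_n(\mO_F\otimes\mO^+)$. For large $s$, the action of $K(p^s)$ on $W$ extends to a rigid analytic action of $\mathbb K_s$ which is trivial modulo $p$. The Tate algebra $\mO(\mathbb K_s)$ over $L$, with left translation, is an analytic representation of $K(p^s)$.

For a complex of Banach spaces, $\bH^i$ denotes the cocycles modulo the closure of the coboundaries. A finite triangulation of the Borel--Serre compactification gives such a complex computing $\HH^*_?(Y_K,W)$, and hence Banach spaces $\bH^i_?(Y_K,W)$. Their unit balls are the images of the $\HH^i_?(Y_K,W^+)$. \emph{They are analytic $\wh\T$-modules.} Indeed, $\HH^i_?(Y_K,W^+)/p^m$ embeds in $\HH^i_?(Y_K,W^+/p^m)$, which gives continuity. Moreover $W^+/p$ is a module over a finite ring, so it has a finite filtration whose graded pieces are direct sums of copies of finitely many simple modules. Hence one open ideal kills $\HH^i_?(Y_K,W^+/p)$.

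\subsection{Cusp forms on $\tG$}

Give $\mathsf V=\mathsf V^+\oplus\mathsf V^-=F^n\oplus F^n$ the standard split skew-hermitian form, and let $\tG/\Q$ be its isometry group. Thus $\tG=\Res_{F^+/\Q}\mathrm U(n,n)$ if $F$ is CM, and $\tG=\Res_{F/\Q}\Sp_{2n}$ if $F$ is totally real. Put $h=2n$ in the first case and $h=2n+1$ in the second. Put $g=n[F:\Q]$, so that $g(h-n)=2d$.

A $\Z$-basis of $\mO_F^n\subset\mathsf V^-$, together with the basis of $\mathsf V^+$ dual to it for the trace of the form, gives $\tG\subset\Sp_{2g}$. We write elements in $g\times g$ blocks as $\gamma=\left(\begin{smallmatrix}\gamma_a&\gamma_b\\\gamma_c&\gamma_d\end{smallmatrix}\right)$. The stabilizer of $\mathsf V^+$ is $P=G\ltimes N$, where $G$ is identified with the Levi subgroup by means of $\gamma_d$. The group $N$ is abelian of dimension $d$, and the symmetric domain $\mf D$ of $\tG$ has complex dimension $d$.

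Fix $\wt K^p\subset\tG(\A^{p,\infty})$ which is standard hyperspecial outside $S$, lies in a principal congruence subgroup of $\Sp_{2g}(\wh\Z^p)$ of level at least $3$, and satisfies $\wt K^p\cap P=K^p\ltimes(\wt K^p\cap N)$. (At the primes of $S\setminus\{p\}$, ask that $\gamma_d\in K^p$ and that $\gamma_b,\gamma_c$ be highly divisible.) For a compact open $H\subset\tG(\Q_p)$, let $\tX_H$ be the locally symmetric variety of level $H\wt K^p$, viewed over $C$. Let $j:\tX_H\to\tX^*_H$ be its minimal compactification.

Let $\mc S$ be the unnormalized Satake map from $\tG$ to $G$. For $v\notin S$ there is a Hecke polynomial $\wt P_v$ for $\tG$ whose roots are $q_v^{(h-1)/2}$ times the Satake parameters of the standard transfer to $\GL_h(F_v)$. It satisfies
\begin{equation}\label{eq:satake}
\mc S(\wt P_v)(X)=P_v(X)\cdot q_v^{n(h-1)}P^\vee_{v^c}(q_v^{1-h}X)\cdot(X-q_v^n)^{h-2n},
\end{equation}
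where $P^\vee$ is the monic polynomial with the inverse roots (\cite[Section 5.2]{Sch15}, \cite[Section 5]{NT}). Let $\wt\T^S$ be the $\mO_L$-algebra generated by the coefficients of the $\wt P_v$.

Let $A$ be the abelian scheme on $\tX_H$ and put $\mc E=\omega_{A^\vee}\subset\HH_1^{\mathrm{dR}}(A)$, a locally free $F\otimes\mO$-module of rank $n$. Its torsor of bases turns an algebraic representation $V$ of $G$ into a vector bundle. The character $\det_\Q=\mathrm N_{F/\Q}\circ\det$ gives the ample line bundle $\omega$ on $\tX_H^*$. Let $\Cusp(V,H)$ be the space of holomorphic cusp forms of weight $V$, that is, of sections of the subcanonical extension of this bundle. We call $\kappa$ \emph{spread} if $\kappa_{\tau,i}-\kappa_{\tau,i+1}>h$ for all $\tau$ and $i<n$. We call it \emph{very regular} if moreover $\kappa_{\tau,n}>2h$ for all $\tau$. Put
\[
\wt\Theta_\tau(X)=\Theta_\tau^\vee(X)\cdot(-1)^n\Theta^\vee_{\tau c}(1-h-X)\cdot(X+n)^{h-2n}\in Z(\mf g)[X].
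\]
The following known result is our only automorphic input.

\begin{theorem}\label{thm:classical}
Let $\kappa$ be very regular. Then $\wt\T^S$ acts semisimply on $\Cusp(V_\kappa,H)$. For each eigensystem there is a continuous representation $\Gal_{F,S}\to\GL_h(\ol\Q_p)$ with Frobenius polynomials $\wt P_v$. Its $\tau$-Sen polynomial is the value of $\wt\Theta_\tau$ on $V_\kappa$.
\end{theorem}
\begin{proof}
The space is a direct sum of contributions of cuspidal representations $\pi$ with $\pi_\infty$ in the holomorphic discrete series. They are cohomological for the algebraic representation $\wt V$ whose $N$-coinvariants are $V_\kappa\otimes\det_\Q^{\,n-h}$. The highest weight of $\wt V$ is regular. If $F$ is imaginary quadratic, the theorem is \cite[Theorem 2.3.3]{ACC}; see \cite[Section 3.2]{IM} for the normalization.

In the other cases, $\pi$ has a transfer to an automorphic representation of $\GL_h(\A_F)$ which respects infinitesimal characters and the Satake parameters at all $v\notin S$. For CM fields with $F^+\ne\Q$ this is \cite[Corollaire 5.3]{Lab}, which applies because the weight is regular. For totally real fields it is the main theorem of \cite{CFK}; see Section 2 there for the set of places. The entries of the infinitesimal character at $\tau$ are the roots of $\wt\Theta_\tau$ on $V_\kappa$, increased by $(h-1)/2$. Any two of them differ by more than $h$.

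Write the cuspidal support of the transfer as $\{\Pi_i|\cdot|^{s_i}\}$, with $\Pi_i$ unitary on $\GL_{h_i}$ and $s_i\in\R$. Unitarity of $\pi$ at one unramified place gives $|s_i|\le(h-1)/2$. By strong multiplicity one, $\Pi_i^{c,\vee}|\cdot|^{-s_i}$ is also in the support. As $\Pi_i$ is unitary, the infinitesimal character of this member is that of $\Pi_i|\cdot|^{s_i}$ translated by $-2s_i$. The spacing of the entries forces $s_i=0$ and $\Pi_i^{c,\vee}\simeq\Pi_i$. So each $\Pi_i|\cdot|^{(h_i-h)/2}$ is regular algebraic, cuspidal and polarizable. It has a Galois representation with the expected Frobenius polynomials and Hodge--Tate weights \cite[Theorem 2.1.1]{BLGGT}, and we take the direct sum.
\end{proof}

Call an ideal of $\wt\T^S$ \emph{classical} if it contains a power of $p$ and the annihilator of a finite sum of spaces $\Cusp(V_\kappa,H)$ with $\kappa$ very regular. Let $\Tcl$ be the completion of $\wt\T^S$ for these ideals. By Theorem \ref{thm:classical} and \cite[Example 2.32]{Che}, it is profinite and carries a continuous $h$-dimensional determinant $\wt D$ with Frobenius polynomials $\wt P_v$.

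\subsection{The anticanonical tower}\label{ss:tower}

We pass to adic spaces over $C$. At full infinite level, the Hodge--Tate map is an $F$-linear surjection $\mathsf V\otimes\mO\to\mc E$ with Lagrangian kernel. The resulting period map to the Lagrangian Grassmannian extends to the minimal compactification and is invariant under Hecke correspondences away from $p$ \cite[Theorems 3.3.18 and 4.1.1]{Sch15}.

Let $\wh\cU\subset\varprojlim_H\tX_H^*$ be the locus where the Lagrangian is spanned by the columns of $\binom1x$, for a symmetric $g\times g$ matrix $x$ with $|x_{ij}|\le1$. A superscript $\circ$ on a space will denote the complement of the boundary. On the perfectoid space $\wh\cU^\circ$, the Hodge--Tate map restricts to a basis $e:\mathsf V^-\otimes\mO\simeq\mc E$. Both $x$ and $e$ are invariant under Hecke correspondences away from $p$. If $\gamma\in\tG(\Q_p)$ and both $y$ and $y\gamma$ lie in $\wh\cU^\circ$, then
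\begin{equation}\label{eq:cocycle}
e(y\gamma)=e(y)\,(\gamma_d-x(y)\gamma_b).
\end{equation}
The element $t=\on{diag}(p1_g,p^{-1}1_g)$ satisfies $x(yt)=p^2x(y)$ and $e(yt)=p^{-1}e(y)$.

Choose homogeneous $\phi_1,\dots,\phi_b\in\Z[x_{ij}]$ of positive degree whose reductions generate the invariants of $\GL_g(\mathbf F_p)$ acting on symmetric matrices. Modulo $p$, their only common zero is $0$. For $J\subset\{1,\dots,b\}$ put $\phi_J=\prod_{i\in J}\phi_i$ and $\wh\cU_J=\{|\phi_J|=1\}\subset\wh\cU$.

Fix a large integer $s$ with $K(p^s)\subset K_p$. For $0\le r\le\infty$ put
\[
H_r=\{\gamma\in\tG(\Q_p)\cap\Sp_{2g}(\Z_p):\ \gamma_d\in K_p,\ \ \gamma_c\equiv0\bmod p^s,\ \ \gamma_b\equiv0\bmod p^{s+2r}\},
\]
where $\gamma_b=0$ if $r=\infty$. We have $H_r=(H_r\cap N)H_\infty$ and $[H_0:H_r]=p^{2dr}$. For finite $r$ write $\tX_r=\tX_{H_r}$. The set $\wh\cU_J$ is $H_0$-stable, so it is the preimage of a quasi-compact open $\cU_{J,r}\subset\tX_r^*$. We omit $J$ when it is empty. For an open $\cV\subset\cU_0$, we write $\cV_r$ and $\wh\cV$ for its preimages.

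\begin{proposition}\label{prop:geom}
The following hold for large $s$. In (3) and (4) we take $K_p=K(p^s)$.
\begin{enumerate}[label=(\arabic*)]
\item Each $\cU_{J,r}$ is affinoid, and the diamond $\varprojlim_r\cU_{J,r}$ is affinoid perfectoid. So is its base change along any finite morphism to some $\tX^*_{r_0}$.
\item The space $\cU_0^\circ$ has a basis of affinoids $\cV$ for which $\bigcup_r\mO(\cV_r)$ is dense in $\mO(\wh\cV)^{H_\infty}$.
\item The ring $\mO^+(\cU_{J,0})/p$ is finite over an $\mO_C$-subalgebra generated by reductions of polynomials in $x$ and $\phi_J^{-1}$. For some $k\ge1$ there is $\Ha\in\HH^0(\tX^*_0,\omega^k)$ whose value $\Ha(e)$ in the basis $e$ is congruent to $\phi_J$ modulo $p$ on $\wh\cU_J$, and such that the regular functions on the affine variety $\{\Ha\ne0\}$ are dense in $\mO(\cU_{J,0})$.
\item Fix $s_1$ before choosing $s$. On a smooth toroidal compactification of $\tX_0$ with simple normal crossings boundary, the preimage of $\cU_0$ is covered by opens on which the canonical extension of $\mc E$ has an $F\otimes\mO$-basis $e'$ such that $e'^{-1}e$ takes values in $\mathbb K_{s_1}$.
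\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $\mc Y_m$ be the anticanonical locus $\mc X^*_{\Gamma_0(p^m)}(\epsilon)_a$ of the Siegel variety, where $\Gamma_0(p^m)$ is defined by $\gamma_b\equiv0\bmod p^m$. By \cite[Section 3.2]{Sch15}, $\mc Y_{m+1}$ is the preimage of $\mc Y_m$, these spaces are affinoid for large $m$, and the completed union of their rings is perfectoid. The same is true at full level. For small $\epsilon$ the matrix $x$ is defined over this locus, and for large $a$ the locus contains $\{|x_{ij}|\le|p|^{2a}\}$ \cite[proof of Theorem 3.3.18]{Sch15}.

Translation by $t^a$ therefore identifies $\cU_{J,0}$ with an open subset of an affinoid which is finite over $\mc Y_{s-2a}$. This subset is rational. Indeed, approximate the functions $x_{ij}$ and $\phi_J$ at some finite level; then $\cU_0$ is cut out by the coefficients of the characteristic polynomials of the former, and $\cU_{J,0}$ by the norm of the latter. Since
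\begin{equation}\label{eq:levels}
t^{-a}H_rt^a=t^{-a}H_0t^a\cap\Gamma_0(p^{s+2r-2a}),
\end{equation}
the diamonds in question are rational subsets of cofiltered limits of spaces finite over $\varprojlim\mc Y_m$. A finite algebra over a perfectoid ring has a universal perfectoidization \cite[Theorem 10.11]{BS}, so they are affinoid perfectoid.

(2) The variety $\tX_0$ is closed in a finite \'etale cover of the Siegel variety \cite[Section 4.1]{Sch15}. By \eqref{eq:levels}, $\tX_r$ is open and closed in the pullback of the Siegel tower to $\tX_0$. Consider the property that a tower of affinoids has an affinoid perfectoid limit in which the functions of finite level are dense. It passes to rational subsets, to finite \'etale covers, and to Zariski closed subsets \cite[Section 2.2]{Sch15}. Now start from the rational subsets of $\mc Y_{s-2a}$ which avoid the boundary.

(3) For large $s$, the construction of \cite[Lemma 2.1.1 and proof of Theorem 4.3.1]{Sch15} gives a projective formal model of $\tX_0^*$ and an ample model of $\omega$. Modulo $p$, the principal Pl\"ucker coordinates descend to sections $\sigma_i$ of this sheaf with no common zero, and $\{\sigma_0\neq0\}=\on{Spf}\mO^+(\cU_0)$. The map to projective space given by the $\sigma_i$ is finite, and the $\sigma_i/\sigma_0$ are minors of $x$. For large $s$ the function $\phi_J$ also descends modulo $p$, and inverting it gives $\mO^+(\cU_{J,0})/p$. This proves the first claim.

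For large $k$, ampleness shows that $\sigma_0^k\phi_J$ extends to a global section modulo $p$ which is divisible by $\sigma_0$, and that this section lifts to characteristic zero. Let $\Ha$ be a lift. Its nonvanishing locus on the model is $\on{Spf}\mO^+(\cU_{J,0})$, which gives the density.

(4) We use \cite[Section 1]{PS}. On the normalized integral toroidal Siegel model of level $p^s$, the Hodge--Tate map modulo $p^s$ extends over the boundary, and its cokernel is killed by $p^2$. Choose a compactification of $\tX_0$ which maps to the generic fiber of this model. Lift the map locally, pull back, and restrict to $\mathsf V^-$ to obtain $e''$. As $|x_{ij}|\le1$, the basis $e$ generates the image of the integral Hodge--Tate map. Hence $e^{-1}e''\equiv1\bmod p^{s-2}$. Let $e'$ be the $F$-linear component of $e''$. The projection onto this component has denominators which depend only on $F$.
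\end{proof}

\section{Infinitesimal action on cusp forms for $\tG$}\label{s:tG}

\subsection{Perfectoid cusp forms}

Cohomology of adic spaces is \'etale cohomology. Tensor products with $\mO^+$ are over $\mO_L$. We pull sheaves back along the tower without changing notation.

\begin{lemma}\label{lem:acyclic}
Let $\mc G$ be a constructible sheaf of torsion $\mO_L$-modules on the variety $\tX^*_{r_0}$. Then $\varinjlim_r\HH^i(\cU_{J,r},\mc G\otimes\mO^+)$ is almost zero for $i>0$.
\end{lemma}
\begin{proof}
We argue as in \cite[Section 11]{BS}. The assertion is stable under extensions and direct summands. A local system of $\mO_L/\varpi$-vector spaces on a stratum becomes unipotent on a finite \'etale cover of degree prime to $p$, and it is a summand of the pushforward of its pullback. So we may assume that $\mc G=f_*j'_!(\mO_L/\varpi)$, where $f:X'\to\tX_{r_0}^*$ is finite and $j'$ is the complement of a closed subvariety $Z'\subset X'$.

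By Proposition \ref{prop:geom}(1), the base changes of $\varprojlim\cU_{J,r}$ to $X'$ and to $Z'$ are affinoid perfectoid, with integral rings $A_{X'}^+$ and $A^+_{Z'}$. Our cohomology is almost that of the complex $[A^+_{X'}/\varpi\to A^+_{Z'}/\varpi]$. This map is almost surjective by \cite[Theorem 7.4 and Remark 7.5]{BS}.
\end{proof}

If $M$ is a discrete module, then $H_r$ acts on $M$ through $\gamma_d$ once $r$ is large. So $M$ defines a local system on $\tX_r$, and we put
\[
\cF_J(M)=\varinjlim_r\HH^0(\cU_{J,r},j_!M\otimes\mO^+).
\]
This is a $\wt\T^S$-module. The functor $\cF_J$ is left exact and commutes with filtered unions. It is almost exact by Lemma \ref{lem:acyclic}.

Now let $W$ be an analytic representation, and choose $s_1$ such that $\mathbb K_{s_1}$ acts on $W$, trivially modulo $p$. Whenever we use the next definition, we shrink $K_p$ to $K(p^s)$, with $s\geq s_1$ as in Proposition \ref{prop:geom}.

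\begin{definition}
For $0\le r\le\infty$, let $B_{J,r}(W)$ be the space of sections $f$ of $\mO\,\wh\otimes_LW$ on $\wh\cU_J^\circ$ which tend to zero at the boundary and satisfy
\[
f(y\gamma)=(\gamma_d-x(y)\gamma_b)^{-1}f(y)\qquad(\gamma\in H_r).
\]
The first condition means that $|f|$ is arbitrarily small outside a suitable quasi-compact subset.
\end{definition}

These are Banach spaces for the supremum norm. The algebra $\wt\T^S$ acts on them by operators of norm at most $1$, and $Z(\mf g)$ acts through $W$. Since $\mO^+$ is $p$-adically complete on a perfectoid space, $B_{J,\infty}(W)^+=\varprojlim_m\cF_J(W^+/p^m)$. The transition maps are almost surjective. Lifting successively, with losses whose valuations have arbitrarily small sum, we find that
\begin{equation}\label{eq:modp}
B_{J,\infty}(W)^+/p^m\longrightarrow\cF_J(W^+/p^m)\quad\text{is injective and almost surjective.}
\end{equation}

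\subsection{Normalized traces}

For $r\le r'<\infty$ let $R_r:B_{J,r'}(W)\to B_{J,r}(W)$ be the average over $H_r/H_{r'}$, for the action $(\gamma f)(y)=(\gamma_d-x(y)\gamma_b)f(y\gamma)$.

\begin{proposition}\label{prop:trace}
The maps $R_r$ extend to continuous projectors $B_{J,\infty}(W)\to B_{J,r}(W)$, and $R_rf\to f$ for every $f$. They commute with $\wt\T^S$, with restriction from $J$ to $J'\supset J$, and with continuous equivariant maps in $W$.
\end{proposition}

We first need an estimate for valued fields. Call a rank one point $v$ of a smooth $d$-dimensional adic space over $C$ \emph{divisorial} if the reduction of its completed residue field $\mc H(v)$ has transcendence degree $d$ over $\ol{\mathbf F}_p$. Shilov points of affinoid opens are divisorial. So are the images and preimages of divisorial points under \'etale maps.

Let $y_1,\dots,y_d\in\mO_{\mc H(v)}$ lift a separating transcendence basis. By the stability theorem \cite[5.3.2]{BGR}, $\mc H(v)$ is finite and unramified over the Gauss completion of $C(y_1,\dots,y_d)$. Thus the derivations $\partial/\partial y_i$ preserve $\mO_{\mc H(v)}$, and the \emph{K\"ahler norm}
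\[
\|a\,dy_1\wedge\dots\wedge dy_d\|_v=|a|_v
\]
does not depend on the $y_i$. Every form $d\log a_1\wedge\dots\wedge d\log a_d$ has norm at most $1$.

\begin{lemma}\label{lem:different}
Let $w$ map to a divisorial point $v$ under an \'etale map. Let $\theta\ne0$ be a $d$-form at $v$ and put $\delta=\|\theta\|_w/\|\theta\|_v$. Then $\delta\le1$, and $|\Tr_{\mc H(w)/\mc H(v)}a|\le\delta|a|$ for all $a\in\mc H(w)$.
\end{lemma}
\begin{proof}
Both value groups are $|C^\times|$. By stability, $\mO_{\mc H(w)}$ is finite free over $\mO_{\mc H(v)}$ and its special fiber is a field. It is therefore a relative complete intersection. By Tate's theorem \cite[Appendix]{MR}, its different is the Fitting ideal of the module of relative differentials. This ideal is generated by the Jacobian of coordinates at $v$ with respect to coordinates at $w$, and that Jacobian has absolute value $\delta$.
\end{proof}

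\begin{proof}[Proof of Proposition \ref{prop:trace}]
\emph{Step 1: charts.} The Kodaira--Spencer isomorphism $\Omega^d\simeq\omega^{h-n}$ is equivariant for $\tG(\A^\infty)$. On the toroidal compactification it extends to $\Omega^d(\log)\simeq\omega^{h-n}$ \cite[Proposition 3.4]{Mum}. So a $d$-form $\theta$ has a value $\theta(e)$ in the basis $e$. By \eqref{eq:cocycle}, the absolute value of $\theta(e)$ is well defined at finite level. For a divisorial point $w\in\cU_r^\circ$ put
\[
\nu(w)=\|\theta\|_w/|\theta(e)|_w,
\]
which is independent of $\theta\neq0$.

By \cite[Theorem 1.18]{Kie}, the toroidal preimages of $\cU_0$ and of $\cU_{J,0}$ have finite covers by charts $\mc Z\times\mathbf B^k$. Here $\mc Z$ is a smooth affinoid, and the boundary is $z_1\cdots z_k=0$ in the coordinates of the closed polydisc $\mathbf B^k$. We may assume that each chart has a basis $e'$ as in Proposition \ref{prop:geom}(4), and that $\mc Z$ has a volume form $\theta_{\mc Z}$. Put $\theta=\theta_{\mc Z}\wedge d\log z_1\wedge\dots\wedge d\log z_k$. Then $|\theta(e)|$ is bounded above and below on the chart, and $\|\theta\|_v$ is bounded above. Hence $\nu\le c_1$ on $\cU^\circ_0$, for some constant $c_1$.

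Call a \emph{cell} a subset $\mc Z\times\{|z_1|=\varrho_1,\dots,|z_k|=\varrho_k\}$ of a chart for $\cU_{J,0}$, with $\varrho_i\in|C^\times|$. Cells contain all classical points of $\cU^\circ_{J,0}$. A Shilov point $v$ of a cell is the Gauss point over a Shilov point $v_0$ of $\mc Z$, and $\|\theta\|_v=\|\theta_{\mc Z}\|_{v_0}$. Hence $\nu\ge c_2>0$ at the Shilov points of all cells.

\emph{Step 2: a pointwise bound.} Let $w\in\cU_r^\circ$ lie over a divisorial point $v\in\cU_0^\circ$. As $t^{-r}H_rt^r\subset H_0$, translation by $t^r$ gives an \'etale map $\varphi:\cU_r^\circ\to\cU_0^\circ$ with $\varphi^*e=p^{-r}e$. Since $g(h-n)=2d$, the first assertion of Lemma \ref{lem:different} gives
\[
\nu(w)\le|p|^{2dr}\nu(\varphi(w))\le c_1|p|^{2dr}.
\]
On the other hand, $[\mc H(w):\mc H(v)]$ is a positive integer at most $p^{2dr}$, so its $p$-adic absolute value is at least $|p|^{2dr}$. Lemma \ref{lem:different} with $a=1$ gives $\nu(w)\ge\nu(v)|p|^{2dr}$. If $w'\in\cU_{r'}^\circ$ lies over $w$, the lemma now shows that
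\[
|\Tr_{\mc H(w')/\mc H(w)}a|\le\frac{\nu(w')}{\nu(w)}|a|\le\frac{c_1}{\nu(v)}\,|p|^{2d(r'-r)}|a|.
\]
Let $\cV\subset\cU_0^\circ$ be affinoid. The Shilov points of $\cV_r$ are the points over those of $\cV$. So the normalized trace $\mO(\cV_{r'})\to\mO(\cV_r)$ has norm bounded independently of $r$ and $r'$. If $\cV$ is a cell, the bound is $c_1/c_2$.

\emph{Step 3: gluing.} On a chart, multiplication by $e'^{-1}e$ is an isometry which turns equivariant sections into invariant ones. It turns $R_r$ into the normalized trace tensored with the identity of $W$. So the bounds of Step 2 apply to $R_r$.

Let $f\in B_{J,\infty}(W)$. Over an affinoid as in Proposition \ref{prop:geom}(2) which lies in a chart, we can define $R_rf$ by continuity, and $R_rf\to f$. These sections glue to an $H_r$-equivariant section on $\wh\cU_J^\circ$, and the convergence is uniform on quasi-compact subsets. Over a cell, the equality $R_rf=R_r(R_{r'}f)$ gives $\|R_rf\|\le(c_1/c_2)\|f\|$ in the limit $r'\to\infty$. It follows that $R_rf$ is bounded by $(c_1/c_2)\|f\|$ and tends to zero at the boundary, uniformly in $r$. Thus $R_rf\in B_{J,r}(W)$, and $R_rf\to f$ uniformly. The compatibilities are clear on $\bigcup_rB_{J,r}(W)$, which is now known to be dense.
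\end{proof}

\subsection{The Sen polynomial at finite level}

Fix $J$, and let $\Ha$ and $k$ be as in Proposition \ref{prop:geom}(3). Let $\cA=\mO(\mathbb K_{s_0})$ for some $s_0\ge1$, with $s$ large enough for $\cA$. We give algebraic subrepresentations $V\subset\cA$ the induced norm. Evaluating cusp forms in the basis $e$, we obtain Hecke-stable spaces
\[
E_{r,i}(V)=\phi_J^{-p^i}\cdot\Cusp(V\otimes{\det}_\Q^{kp^i},H_r)\ \subset\ (\Ha(e)/\phi_J)^{p^i}\cdot B_{J,r}(V)
\]
of $V$-valued functions on $\wh\cU^\circ_J$. Each is a Hecke-equivariant quotient of a space of classical cusp forms. If $V$ is irreducible of spread weight, the weight of these cusp forms is very regular for large $i$. We only consider such $i$.

\begin{lemma}\label{lem:dense}
Let $r<\infty$.
\begin{enumerate}[label=(\arabic*)]
\item The $B_{J,r}(V)$, for $V\subset\cA$ irreducible algebraic of spread weight, span a dense subspace of $B_{J,r}(\cA)$.
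\item For such $V$, the elements of the form $\lim_if_i$ with $f_i\in E_{r,i}(V)$ are dense in $B_{J,r}(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\cA_0$ be the sum of these $V$. It is stable under left and right translation. Let $m_\lambda$ be the highest matrix coefficient of $V_\lambda$, a monomial in the leading principal minors. On $\mathbb K_{s_0}$ it is congruent to $1$ modulo $p$. For spread $\mu$ we have $m_{\lambda+p^i\mu}=m_\lambda m_\mu^{p^i}\in\cA_0$, and this tends to $m_\lambda$. So the closure of $\cA_0$ contains all algebraic functions, and equals $\cA$.

Thus $\cA^+/p^m$ is the union of the $V'^+/p^m$, for finite-dimensional subrepresentations $V'\subset\cA_0$. By \eqref{eq:modp}, the assertion holds for $r=\infty$. Now apply $R_r$.

(2) By Proposition \ref{prop:geom}(4), an element of $B_{J,r}(V)$ is a section of the automorphic bundle on $\cU_{J,r}^\circ$ whose coordinates, in local bases of the canonical extension, tend to zero at the boundary. By Riemann extension, these are exactly the sections of the subcanonical extension. Its pushforward to $\tX_0^*$ is coherent. So Proposition \ref{prop:geom}(3) shows that the fractions $f=\Phi/\Ha^a$, with $\Phi\in\Cusp(V\otimes\det_\Q^{ka},H_r)$, are dense. For $p^i\ge a$, take
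\[
f_i=\phi_J^{-p^i}(\Phi\,\Ha^{p^i-a})(e)=(\Ha(e)/\phi_J)^{p^i}f.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:discrete}
Let $K_p$ be arbitrary and let $M$ be a discrete module. For $\xi\in\cF_J(M)$ and $\eps\in\mf m_C$, the element $\eps\xi$ is killed by a classical ideal.
\end{corollary}
\begin{proof}
We may assume that $M$ is finite. Shrinking $K_p$ and increasing $s$ induces an injection on $\cF_J(M)$, so we may assume that $K_p=K(p^s)$ acts trivially. By left exactness it is then enough to treat $\cA^+/p^m$. By \eqref{eq:modp}, $\eps\xi$ lifts to $f\in B_{J,\infty}(\cA)^+$. By Proposition \ref{prop:trace} and Lemma \ref{lem:dense}, $f$ is congruent modulo $p^m$ to a finite sum of elements of spaces $E_{r,i}(V)$.
\end{proof}

\begin{lemma}\label{lem:analytic}
For each $r<\infty$ there is an open ideal $I\subset\Tcl$ such that $B_{J,r}(W)$, $B_{J,r}(\cA)$ and all the $E_{r,i}(V)$ are $I$-analytic.
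\end{lemma}
\begin{proof}
By \eqref{eq:modp} and Corollary \ref{cor:discrete}, the actions extend to $\Tcl$ with continuous orbit maps. Take an element of the unit ball of one of these spaces, and reduce modulo $p$ its coordinates in an orthonormal basis of the coefficients. The automorphy factor and $\Ha(e)/\phi_J$ are trivial modulo $p$. So the reductions lie in
\[
\Xi=\HH^0(\cU_{J,r},j_!(\mO_L/p)\otimes\mO^+).
\]
It is enough to find a classical ideal which kills $p^{1/2}\Xi$.

We use Zavyalov's theorem \cite[Section 1.2]{Zav}: for an admissible $\mO_C$-algebra $A_0$ and a Zariski-constructible $\mathbf F_p$-sheaf $\mc G$ on its generic fiber, the cohomology groups of $\mc G\otimes_{\mathbf F_p}\mO^+/p$ are almost finitely generated over $A_0$. The ring $\mO^+(\cU_{J,r})$ is finite over $\mO^+(\cU_{J,0})$ by \cite[6.4.1]{BGR}. So by Proposition \ref{prop:geom}(3), $\Xi$ is almost finitely generated over a ring $A_1$ of functions of $x$, which commute with $\wt\T^S$. Choose $\xi_1,\dots,\xi_u$ with $p^{1/4}\Xi\subset\sum A_1\xi_l$. By Corollary \ref{cor:discrete}, one classical ideal kills all the $p^{1/4}\xi_l$. It therefore kills $p^{1/2}\Xi$.
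\end{proof}

\begin{theorem}\label{thm:tG}
For $r<\infty$, the polynomials $\Sen_{\wt D,\tau}(X)$ and $\wt\Theta_\tau(X)$ act in the same way on $B_{J,r}(W)$.
\end{theorem}
\begin{proof}
Choose $s_0$ so that $\mathbb K_{s_0}$ acts on $W$. The maps $W\to\cA$ given by $w\mapsto(\gamma\mapsto\lambda(\gamma^{-1}w))$, for $\lambda$ in the dual of $W$, are equivariant and jointly injective. By Lemmas \ref{lem:rig} and \ref{lem:analytic} we may therefore assume $W=\cA$. By Lemma \ref{lem:dense} it is enough to consider $f=\lim f_i\in B_{J,r}(V)$ with $f_i\in E_{r,i}(V)$.

Let $\sigma\in\Tcl^{\rig}$ be a coefficient of $\Sen_{\wt D,\tau}$, and let $z$ be the corresponding coefficient of $\wt\Theta_\tau$. By Lemmas \ref{lem:rig} and \ref{lem:analytic}, $\sigma$ is a limit of elements of $\wt\T^S[1/p]$ in operator norm, uniformly on $B_{J,r}(V)$ and all the $E_{r,i}(V)$. Hence $\sigma f=\lim\sigma f_i$. By Theorem \ref{thm:classical}, $\sigma$ acts on $E_{r,i}(V)$ by the value of $z$ on $V\otimes\det_\Q^{kp^i}$. This is a polynomial in $kp^i$, so it tends to the value of $z$ on $V$.
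\end{proof}

\section{From $\tG$ to $\GL_n$}\label{s:cusps}

\subsection{Local cohomology at the cusps}

In this subsection $K_p$ is arbitrary. Let $\mc T_r\subset\cU_r$ be the locus where all $|x_{ij}|<1$. It is closed in the adic space $\tX^*_r$, because it is the preimage of a closed point of the special fiber of the Grassmannian. Its complement in $\cU_r$ is $\bigcup_i\cU_{\{i\},r}$. For a discrete module $M$ put
\[
\HH^i_{\mc T}(M)=\varinjlim_r\HH^i_{\mc T_r}(\tX_r^*,j_!M\otimes\mO^+),\qquad\cF^i(M)=\bigoplus_{|J|=i}\cF_J(M).
\]
The $\cF^i(M)$ form an augmented \v{C}ech complex. By excision and Lemma \ref{lem:acyclic}, the natural Hecke-equivariant map
\begin{equation}\label{eq:cech}
\HH^i(\cF^\bullet(M))\longrightarrow\HH^i_{\mc T}(M)
\end{equation}
is an almost isomorphism.

Consider the complex manifold
\[
Y_r^P=P(\Q)\backslash\bigl(\mf D\times P(\A^\infty)/(P(\A^\infty)\cap H_r\wt K^p)\bigr).
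\]
The projection $\pr:Y_r^P\to Y_K$ is a bundle of compact $d$-dimensional tori. The components of $Y_r^P$ index a finite set $Z_r\subset\tX_r^*$ of zero-dimensional cusps. By reduction theory \cite[Chapter III]{AMRT}, $Z_r$ has a basis of complex neighborhoods whose intersections with $\tX_r$ embed in $Y_r^P$ as homotopy equivalences. Together with Verdier and Poincar\'e duality, this gives for finite $M$
\begin{equation}\label{eq:local}
\HH^i(Z_r,Rj_*M)=\HH^i(Y_r^P,M),\qquad\HH^i_{Z_r}(\tX^*_r,j_!M)=\HH_c^i(Y^P_r,M),
\end{equation}
compatibly with cup products, pullbacks and traces.

The preimage of $Z_r$ in $\tX^*_{r'}$ is $Z_{r'}$, because $H_r=(H_r\cap N)H_{r'}$. The set $Z_r$ is stable under Hecke correspondences outside $S$, by the Iwasawa decomposition. We also have $Z_r\subset\mc T_r$. Indeed, the image of such a cusp in the Siegel variety has a lift to infinite level which is fixed by all matrices $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)\in\Sp_{2g}(\Q_p)$, and the only Lagrangian fixed by these is $\mathsf V^+$. We thus obtain a map
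\[
\partial:\HH_c^i(Y_K,M)\xrightarrow{\ \pr^*\ }\HH_c^i(Y_r^P,M)=\HH^i_{Z_r}(\tX_r^*,j_!M)\longrightarrow\HH^i_{\mc T}(M),
\]
which is independent of large $r$ and functorial in $M$. It extends to all discrete modules by passing to the limit. It is $\wt\T^S$-equivariant when $\wt\T^S$ acts on the source through $\mc S$, since $\mc S$ is restriction to $P$ followed by integration along $N$ (cf.\ \cite[Section 5.2]{Sch15}).

To prove that $\partial$ is injective, we need a class on $\tX_r$ which restricts to the fundamental class of the tori. Put $\Lambda=\mO_L/p^m$, $\mf N=N(\Q_p)\cap\Sp_{2g}(\Z_p)\simeq\Z_p^d$ and $\Delta=\bigwedge^d\mf N\otimes\Lambda$. The group $K_p$ acts on $\Delta$ by conjugation.

\begin{lemma}\label{lem:eta}
For large $r$ there is $\eta_r\in\HH^d(\tX_r,\Delta)$ whose pullback to each fiber of $\pr$ generates the top cohomology of that fiber.
\end{lemma}
\begin{proof}
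We first show that a generator of $\HH^d(\mf N,\Delta)=\Lambda$ extends to $\mf N\rtimes K_p$. The subgroup $p^m\mf N\rtimes K_p$ is isomorphic to $\mf N\rtimes K_p$ over $K_p$. So corestriction gives an endomorphism of the Hochschild--Serre spectral sequence for $\mf N$. It is the identity on the row $d$ and zero on the other rows, because $p^m\Delta=0$. Hence all differentials leaving the row $d$ vanish.

The extended class is inflated from a finite quotient $Q$ of $\mf N\rtimes K_p$. For $\gamma,\gamma'\in H_r$, the function $\beta(\gamma)=p^{-s-2r}\gamma_b\gamma_d^{-1}\in\mf N$ satisfies
\[
\beta(\gamma\gamma')\equiv\beta(\gamma)+{}^t\gamma_d^{-1}\beta(\gamma')\gamma_d^{-1}\pmod{p^{s+2r}}.
\]
For large $r$, the map $\gamma\mapsto(\beta(\gamma),\gamma_d)$ is therefore a homomorphism $H_r\to Q$. Pull the class back to $H_r$ and then to $\tX_r$. The $p$-adic completion of the fundamental group of a fiber of $\pr$ is $H_r\cap N$, which $\beta$ identifies with $\mf N$. So the class has the required property.
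\end{proof}

\begin{proposition}\label{prop:inj}
Let $M$ be a discrete module and $\alpha\in\HH^i_c(Y_K,M)$. If $\eps\,\partial\alpha=0$ for some $\eps\in\mO_C$ with $|\eps|>|\varpi|$, then $\alpha=0$.
\end{proposition}
\begin{proof}
We may assume that $M$ is a finite $\Lambda$-module. Put $M^\vee=\on{Hom}(M,\Lambda)$ and suppose that $\alpha\ne0$. As $Y_r^P$ is oriented, Lemma \ref{lem:eta} identifies $\Delta^{-1}$ with the orientation sheaf of $Y_K$. By Poincar\'e duality there is $\beta\in\HH^{d-i}(Y_K,M^\vee\otimes\Delta^{-1})$, supported on one component, with $\alpha\cup\beta\ne0$. Integration along the fibers shows that for all large $r$
\[
\lambda_r=\int_{Y^P_r}\pr^*(\alpha\cup\beta)\cup\eta_r\ne0\quad\text{in }\Lambda.
\]

Fix a large $r_0$ and let $\mc G=Rj_*(M^\vee\otimes\Delta^{-1})$, a bounded constructible complex on $\tX_{r_0}^*$. By Lemma \ref{lem:acyclic}, both maps in
\[
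\varinjlim_r\HH^{d-i}(\cU_r,\mc G\otimes\mO^+)\to\varinjlim_r\HH^0(\cU_r,\mc H^{d-i}(\mc G)\otimes\mO^+)\to\varinjlim_r\HH^0(Z_r,\mc H^{d-i}(\mc G))\otimes\mO_C
\]
are almost surjective. Choose $\eps'\in\mf m_C$ with $|\eps\eps'^2|>|\varpi|$. Using \eqref{eq:local} and the base change map for $Rj_*$, we find for large $r$ a class
\[
\wt\beta\in\HH^{d-i}\bigl(\cU_r,Rj_*(M^\vee\otimes\Delta^{-1})\otimes\mO^+\bigr)
\]
whose stalk along $Z_r$ is $\eps'\pr^*\beta$. Increase $r$ until $\eps\,\partial\alpha$ vanishes at level $r$.

The pairing $j_!M\otimes^{\mathbf L}Rj_*M^\vee\to j_!\Lambda$ gives a cup product
\[
\partial\alpha\cup(\wt\beta\cup\eta_r)\in\HH^{2d}_{\mc T_r}(\cU_r,j_!\Lambda\otimes\mO^+),
\]
which is killed by $\eps$. Since $\mc T_r$ is closed in $\tX_r^*$, we can map it to $\HH^{2d}(\tX_r^*,j_!\Lambda\otimes\mO^+)$. Now $\partial\alpha$ comes from a class supported on $Z_r$, so the product depends only on the stalk of $\wt\beta$ along $Z_r$. It is therefore the image of $a\otimes\eps'$ under
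\[
\HH_c^{2d}(\tX_r,\Lambda)\otimes\mO_C\longrightarrow\HH^{2d}(\tX_r^*,j_!\Lambda\otimes\mO^+),
\]
for a class $a$ with integral $\lambda_r$. This map is an almost isomorphism, by the primitive comparison theorem for constructible sheaves on proper varieties \cite[Theorem 3.13]{Sch13}. Hence $\eps\eps'^2\lambda_r=0$ in $\mO_C/p^m$. This is impossible, as $\lambda_r$ is a nonzero element of $\mO_L/p^m$ and $|\eps\eps'^2|>|\varpi|$.
\end{proof}

\begin{corollary}\label{cor:classical}
For finite $M$, the annihilator of $\HH^*_c(Y_K,M)$ in $\wt\T^S$ is a classical ideal.
\end{corollary}
\begin{proof}
Choose $\eps\in\mf m_C$ with $|\eps^2|>|\varpi|$. For each class $\alpha$, the element $\eps\,\partial\alpha$ comes from a cocycle in $\cF^\bullet(M)$, by \eqref{eq:cech}. By Corollary \ref{cor:discrete}, a classical ideal kills $\eps^2\partial\alpha$. It kills $\alpha$ by Proposition \ref{prop:inj}.
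\end{proof}

\subsection{Compatibility of the Sen polynomials}

By Corollary \ref{cor:classical} and the argument at the end of Section \ref{ss:hecke}, each $\bH^i_c(Y_K,W)$ is an analytic $\Tcl$-module through $\mc S$.

\begin{theorem}\label{thm:compat}
For every analytic representation $W$ of $K_p$, the polynomials $\Sen_{\wt D,\tau}(X)$ and $\wt\Theta_\tau(X)$ act in the same way on $\bH^i_c(Y_K,W)$.
\end{theorem}
\begin{proof}
Pullback to a smaller level has a continuous left inverse, so we may take $K_p=K(p^s)$ with $s$ large. Let $B_r^\bullet$ be the \v{C}ech complex with terms $\bigoplus_{|J|=i}B_{J,r}(W)$. We first construct an equivariant continuous injection
\[
\ol\partial:\bH^i_c(Y_K,W)\longrightarrow\bH^i(B^\bullet_\infty).
\]
By \eqref{eq:modp} and \eqref{eq:cech}, the kernel and cokernel of $\iota_m:\HH^i(B_\infty^{\bullet,+}/p^m)\to\HH^i_{\mc T}(W^+/p^m)$ are killed by $p$. So there is a canonical map ``$p^2\iota_m^{-1}$'': lift $p$ times a class, and multiply the lift by $p$. Composing it with $\partial$ gives
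\[
\HH^i_c(Y_K,W^+)\longrightarrow\varprojlim_m\HH^i(B_\infty^{\bullet,+}/p^m).
\]
By the Milnor sequence, the target is the quotient of $\HH^i(B_\infty^{\bullet,+})$ by $\bigcap_mp^m\HH^i(B^{\bullet,+}_\infty)$. It therefore maps to the unit ball of $\bH^i(B^\bullet_\infty)$. This defines $\ol\partial$, which commutes with $\wt\T^S$ and with $Z(\mf g)$.

Suppose that $\alpha\in\HH_c^i(Y_K,W^+)$ has $\ol\partial\alpha=0$, and let $\xi\in\HH^i(B_\infty^{\bullet,+})$ represent its image. For each $k$ there is $a$ with $p^a\xi\in p^{a+k}\HH^i(B_\infty^{\bullet,+})$. Then $\partial(p^{a+2}\alpha)=0$ in $\HH^i_{\mc T}(W^+/p^{a+k})$. By Proposition \ref{prop:inj}, $p^{a+2}\alpha\in p^{a+k}\HH^i_c(Y_K,W^+)$. As $k$ is arbitrary, $\alpha$ vanishes in $\bH_c^i(Y_K,W)$. So $\ol\partial$ is injective.

By Proposition \ref{prop:trace}, the composites $\bH^i(B_\infty^\bullet)\xrightarrow{R_r}\bH^i(B^\bullet_r)\to\bH^i(B_\infty^\bullet)$ converge pointwise to the identity. Hence the maps
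\[
R_r\circ\ol\partial:\bH^i_c(Y_K,W)\longrightarrow\bH^i(B_r^\bullet)\qquad(r<\infty)
\]
are jointly injective. Their sources and targets are analytic $\Tcl$-modules, by Lemma \ref{lem:analytic} for the targets. So they commute with $\Tcl^{\rig}$, by Lemma \ref{lem:rig}. (No action of $\Tcl^{\rig}$ on $B_\infty^\bullet$ is needed.) They also commute with $Z(\mf g)$, and the theorem follows from Theorem \ref{thm:tG}.
\end{proof}

\section{Twisting and the infinitesimal action for $\GL_n$}\label{s:twist}

\subsection{Twisting and the determinant}

Let $\psi$ be a continuous character of $\Gal_{F,S}$ such that $\psi_G=\psi\circ\on{Art}_F\circ\det$ is trivial on $K^p$. For any coefficients $M$, multiplication by the function $\psi_G^{-1}$ gives
\begin{equation}\label{eq:twist}
\HH^*_?(Y_K,M)\simeq\HH^*_?(Y_K,M\otimes\psi_G|_{K_\infty K_p}).
\end{equation}
The operator $T_{v,i}$ on the right corresponds to $\psi(\Frob_v)^{-i}T_{v,i}$ on the left.

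The orientation character of $K_\infty$ is $\on{sgn}(\det_\Q)^{n+1}$. This is $\psi_{0,G}|_{K_\infty}$, for a power $\psi_0$ of the finite order part of $\cyc$. Hence Poincar\'e duality and \eqref{eq:twist} give a pairing between
\begin{equation}\label{eq:PD}
\HH^i(Y_K,M)\qquad\text{and}\qquad\HH_c^{d-i}(Y_K,M^\vee\otimes\psi_{0,G}|_{K_p}),
\end{equation}
which is perfect for finite $M$. Transposition replaces each root $a$ of $P_v$ by $q_v^{n-1}\psi_0(\Frob_v)^{-1}a^{-1}$. On determinants, this is the operation $D\mapsto D^\vee\otimes\cyc^{1-n}\psi_0^{-1}$.

The determinant of \cite{Sch15} is only defined modulo a nilpotent ideal. The factorization argument of \cite[Section 5.3]{Sch15} gives an exact one once Corollary \ref{cor:classical} is known, as in \cite[Section 6.7]{CGH}. We include the deduction.

\begin{proposition}\label{prop:det}
There is a continuous $n$-dimensional determinant $D$ of $\Gal_{F,S}$ with values in $\wh\T$ such that $D(X-\Frob_v)=P_v(X)$ for all $v\notin S$.
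\end{proposition}
\begin{proof}
By \eqref{eq:PD} and \cite[Example 2.32]{Che}, it suffices to construct $D$ over the finite ring $A=\on{im}(\T^S\to\on{End}\HH_c^*(Y_K,M))$, for $M$ finite. Let $Q_v=(Q_v^{(1)},Q_v^{(-1)},Q^{(0)}_v)$ be the three factors of \eqref{eq:satake}, reversed so as to have constant term $1$. For such a triple $Q$ and a unit $u$, put $Q[u]=\prod_aQ^{(a)}(u^aX)$.

For an odd prime $\ell\notin S$, let $\psi_\ell:\Gal_F\to\Z_\ell$ cut out the cyclotomic $\Z_\ell$-extension. It is surjective on each inertia group above $\ell$. For a finite quotient $\Gamma$ of $\Z_\ell$, the associated $\Gamma$-valued character of $K$ has a kernel $K'$ of index prime to $p$. So pullback to level $K'$ is injective. Apply \eqref{eq:twist} and Corollary \ref{cor:classical} at level $K'$, with coefficients $M\otimes\Z[\Gamma]$, and let $\Gamma$ vary. We obtain a continuous determinant $\wt D_\ell$ of $\Gal_{F,S\cup\{\ell\}}$ over $A[[\Z_\ell]]$ such that
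\begin{equation}\label{eq:Dl}
\wt D_\ell(1-X\sigma)=Q_\sigma[\psi_\ell(\sigma)]
\end{equation}
for $\sigma=\Frob_v$ and $Q_\sigma=Q_v$. Here $\psi_\ell(\sigma)$ is viewed as a unit of the group algebra.

There are finitely many triples over $A$, and each satisfies \eqref{eq:Dl} on a closed set of $\sigma\in\Gal_F$. By Chebotarev's theorem these sets cover $\Gal_F$. If $\psi_\ell(\sigma)\ne0$, then $u\mapsto\psi_\ell(\sigma)$ embeds $A[u^{\pm1}]$ in $A[[\Z_\ell]]$, so the triple is unique. We get a locally constant function $Q^\ell$ on $\{\psi_\ell\ne0\}$, which is invariant under inertia outside $S\cup\{\ell\}$. For different $\ell$ these functions agree on Frobenius elements, hence wherever both are defined.

Given $\sigma$, choose $\gamma$ in an inertia group above $\ell$ with $\psi_\ell(\sigma\gamma)\ne0$, and put $Q_\sigma=Q^\ell_{\sigma\gamma}$. If $(\ell',\gamma')$ is another choice with $\ell'\neq\ell$, then
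\[
Q^\ell_{\sigma\gamma}=Q^\ell_{\sigma\gamma\gamma'}=Q^{\ell'}_{\sigma\gamma\gamma'}=Q^{\ell'}_{\sigma\gamma'}.
\]
So $Q_\sigma$ is independent of all choices. It is locally constant, it factors through $\Gal_{F,S}$, and by density it satisfies \eqref{eq:Dl} for all $\sigma$.

Hence $\wt D_\ell$ factors through the quotient $\Gal_{F,S}\times\Z_\ell$. Its restriction to $\Gal_{F,S}\times\Z$ is a determinant over $A[u^{\pm1}]$ for which $(\sigma,k)$ has reversed characteristic polynomial $Q_\sigma[u^k]$. By \cite[Lemma 5.3.8]{Sch15}, the existence of such a determinant implies that each family $\sigma\mapsto Q^{(a)}_\sigma$ comes from a determinant over $A$. We take $a=1$.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:W}
For every analytic representation $W$ of $K_p$, the polynomials $\Sen_{D,\tau}(X)$ and $\Theta^\vee_\tau(X)$ act in the same way on $\bH^i_?(Y_K,W)$.
\end{theorem}
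\begin{proof}
We begin with compact supports. By \eqref{eq:satake} and Chebotarev's theorem, $\wt D$ acts as the product of $D$, $D^{c,\vee}\otimes\cyc^{1-h}$ and, when $h$ is odd, $\cyc^{-n}$. Let $k$ be an even integer. By \eqref{eq:twist} with $\psi=\cyc^k$, replacing $W$ by $W\otimes\det_\Q^k$ does not change the Banach space $\bH_c^i(Y_K,W)$. It replaces $D$ by $D\otimes\cyc^{-k}$, and $\Theta^\vee_\tau(X)$ by $\Theta_\tau^\vee(X+k)$.

Apply Theorem \ref{thm:compat} to $W\otimes\det_\Q^k$, use \eqref{eq:sen}, and cancel $(X+n)^{h-2n}$. We obtain
\[
\Sen_{D,\tau}(X+k)\,\Sen_{D,\tau c}(1-h-X+k)=\Theta^\vee_\tau(X+k)\,\Theta^\vee_{\tau c}(1-h-X+k)
\]
on $\bH^i_c(Y_K,W)$. This holds for infinitely many $k$, so it is an identity of polynomials in $X$ and $k$ with operator coefficients. After a change of variables it reads
\[
\Sen_{D,\tau}(X_1)\Sen_{D,\tau c}(X_2)=\Theta^\vee_\tau(X_1)\Theta^\vee_{\tau c}(X_2).
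\]
Comparing the coefficients of $X_2^n$ proves the claim.

For ordinary cohomology, let $W'$ be the dual of $W$. By the Hahn--Banach theorem, the pairing \eqref{eq:PD} with $\bH_c^{d-i}(Y_K,W'\otimes\psi_{0,G}|_{K_p})$ separates the points of $\bH^i(Y_K,W)$. By \eqref{eq:sen}, the transpose of $\Sen_{D,\tau}(X)$ is $(-1)^n\Sen_{D,\tau}(1-n-X)$. By the first part and \eqref{eq:thetadual}, this acts as $\Theta_\tau(X)$, which is the transpose of $\Theta^\vee_\tau(X)$.
\end{proof}

We now allow any tame level. Once $D$ exists, the local factors of $\T^S(K^p)$ are Noetherian, and the Hecke action on locally analytic vectors extends continuously to $\T^S(K^p)^{\rig}$, as in \cite[Section 3.1]{IM}.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:main2}
Let $F$ be totally real or CM, let $p$ be a prime, and let $K^p\subset\GL_n(\A_F^{p,\infty})$ be compact open. There is a continuous determinant $D$ of $\Gal_{F,S}$ with values in $\T^S(K^p)$ and with Frobenius polynomials $P_v$. For all $i$, the algebra $Z(\mf g)$ acts on $\wt\HH^{i,\la}$ and on $\wt\HH^{i,\la}_c$ through $\zeta_D^C$.
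\end{theorem}
\begin{proof}
Suppose first that $K^p$ is small, and take the image of the determinant of Proposition \ref{prop:det}. We have $\wt\HH^i_?=\HH^i_?(Y_K,\mc C^{\mathrm{cts}}(K_p,L))$, where the local system is defined by left translation and $K_p$ acts by right translation \cite[Section 2.1]{Eme}. This is the cohomology of a finite complex of admissible Banach representations. Passing to locally analytic vectors is exact \cite[Theorem 7.1]{ST}, so
\[
\wt\HH_?^{i,\la}=\varinjlim_s\HH^i_?(Y_K,W_s).
\]
Here $W_s$ is the space of functions on $K_p$ which are analytic on the cosets of $K(p^s)$. It is an analytic representation. The map from $\HH^i_?(Y_K,W_s)$ to the Hausdorff space $\wt\HH^{i,\la}_?$ is continuous. So it factors through $\bH^i_?(Y_K,W_s)$, and by density it commutes with $\wh\T^{\rig}$. On $W_s$, the action of $z\in Z(\mf g)$ by right translation is the action of $z^\vee$ by left translation. Theorem \ref{thm:W} therefore shows that $\Theta_\tau$ acts on $\wt\HH_?^{i,\la}$ as $\Sen_{D,\tau}$, for every $\tau$. This is the assertion.

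For general $K^p$, let $\ell\notin S$ be an odd prime. The subgroup $K^p(\ell)\subset K^p$ of elements congruent to $1$ modulo $\ell$ is small, and $\wt\HH^*_?(K^p,L)$ is a direct summand of $\wt\HH^*_?(K^p(\ell),L)$. So we obtain a determinant $D_\ell$ of $\Gal_{F,S\cup\{\ell\}}$ with values in $\T^S(K^p)$, which has the required Frobenius polynomials away from $\ell$, and $Z(\mf g)$ acts through $\zeta^C_{D_\ell}$. By Chebotarev's theorem, $D_\ell$ does not depend on $\ell$. Using two values of $\ell$, we see that it is unramified outside $S$ and has Frobenius polynomial $P_v$ for every $v\notin S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The eigensystem $x$ extends continuously to $\T^S(K^p)^{\rig}$. By density, this ring acts through $x$ on the space in Conjecture \ref{conj}. The specialization of $D$ at $x$ is the determinant of $\rho_x$, so $x\circ\zeta^C_D=\zeta^C_{\rho_x}$.
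\end{proof}

\begin{remark}
When $F$ is totally real, one may replace $K_\infty$ by its identity component. The completed cohomology then decomposes according to the characters of $\pi_0(K_\infty)$. Each of these is $\psi_G|_{K_\infty}$ for a character $\psi$ of order at most $2$. By \eqref{eq:twist}, each summand embeds, after a twist by $\psi$, in the cohomology considered above at a smaller tame level. The twist changes neither the Sen polynomials nor the action of $\mf g$. So Corollary \ref{cor:main} holds with this convention too.
\end{remark}

\end{document}
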